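\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,a4wide}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\h}{\hbar}
\newcommand{\sh}{\sqrt\hbar}
\newcommand{\eps}{\epsilon}
\newcommand{\IR}{\mathbb R}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\IE}{\mathbb E}
\newcommand{\IP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\df}{\mathsf d}
\newcommand{\one}{\mathbf 1}
\newcommand{\bb}{\mathbf b}
\newcommand{\bu}{\mathbf u}
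\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Products of diffractive operators]
{Exponential decay for products of diffractive operators, and eigenfunctions of Sinai billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an exponential decay estimate for long products of the operators that describe reflection and diffraction by strictly convex planar obstacles. Grazing rays are allowed, and there is no pressure condition. It follows that a semiclassical measure of a Sinai billiard has full support, unless it is carried by trajectories that never reflect. In finite horizon, eigenfunctions and the Schr\"odinger equation are therefore controlled by any nonempty open set. It also follows that any finite union of disjoint strictly convex planar obstacles has a resonance-free strip, without the no-eclipse condition.
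\end{abstract}

\maketitle

\section{Introduction}

A high frequency wave travelling among convex obstacles is transformed by a unitary operator each time it passes one of them. Suppose that whatever enters some small region of phase space is absorbed, or escapes to infinity. Does a long product of these operators then have an exponentially small norm?

Much is known when the factors are Fourier integral operators associated with smooth hyperbolic maps. The hyperbolic dispersion estimate of Anantharaman and Anantharaman--Nonnenmacher \cite{An,AN,An10} bounds the contribution of one itinerary. Estimates of this type give lower bounds on the entropy of semiclassical measures. They also give resonance-free strips when there are few itineraries, that is, under a pressure condition \cite{Ik,NZ}. In dimension two, the fractal uncertainty principle of Bourgain--Dyatlov \cite{BD} removed that condition. With it, Dyatlov--Jin \cite{DJ} and Dyatlov--Jin--Nonnenmacher \cite{DJN} proved that semiclassical measures of closed negatively curved surfaces have full support. Vacossin \cite{V1,V2} obtained a resonance-free strip for planar obstacles that satisfy Ikawa's no-eclipse condition.

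None of these works has to deal with rays tangent to an obstacle; the role of the no-eclipse condition is to keep them away from the trapped set. Near such rays the derivative of the billiard map is unbounded, stable and unstable curves are cut, and waves are diffracted. In a Sinai billiard they cannot be avoided, and euclidean billiards are singled out in \cite{AS} as the goal to which the theory should be extended. For these billiards the closest earlier results are quantum ergodicity \cite{GL,ZZ}, which concerns almost all eigenfunctions, and the theorem of Burq--Zworski \cite{BZ2}, by which all eigenfunctions are controlled by a neighbourhood of the whole obstacle. For obstacles that may eclipse one another, there is Burq's general resolvent bound, which is exponential in the frequency \cite{B1}.

We answer the question positively for all configurations of disjoint strictly convex planar obstacles, finite or periodic. We deduce the full support theorem for Sinai billiards (Theorem \ref{t:support}), and a resonance-free strip with no condition on the position of the obstacles (Theorem \ref{t:gap}).

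The method differs from that of \cite{DJ,DJN,V1}: it uses no symbolic calculus for long times, and no regularity of invariant foliations. If the norm does not decay, we construct an almost invariant state whose phase space density is the law of a stationary random sequence. This sequence follows the billiard up to errors of size $\sh$. We then magnify the state by $1/\sh$ around a random point. The limit is a tempered distribution on the line. The random sequence forces gaps in its support and in that of its Fourier transform, and these contradict a theorem of Beurling.

Several ingredients have ancestors elsewhere. Exponential weights at scale $\sh$ are used in \cite{SZ}. Couplings subordinate to a unitary matrix appear in \cite{Aa}. Magnification at a typical point goes back to Furstenberg, see \cite{Ho}. Our use of the three lines theorem for a product resembles \cite{SBT}. Quasi-analyticity is also the source of the gain in \cite{BD}.

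The results are stated in Section \ref{s:2}. The main estimate is proved in Sections \ref{s:one} to \ref{s:end}, and applied in Section \ref{s:appl}. Definitions and standard facts are collected in Section \ref{s:def}.

\section{An exponential decay estimate\label{s:2}}

An \emph{obstacle} is a compact convex subset of $\IR^2$ whose boundary is $C^\infty$ with positive curvature. We consider a nonempty family of pairwise disjoint obstacles, of one of two kinds.
\begin{itemize}
\item In the \emph{periodic case} the family is invariant under a lattice $\Gamma$, and finite modulo $\Gamma$. The complement of the obstacles in $\IR^2/\Gamma$ is the Sinai billiard $\cD$.
\item In the \emph{finite case} the family is finite, and $\cD$ is its complement in $\IR^2$.
\end{itemize}
The laplacian on $\cD$ has Dirichlet boundary conditions. We write $P_k=-\h^2(\Delta+k^2)$, and $P=-\h^2\Delta-1$ when $k=1/\h$.

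\subsection{Eigenfunctions and resonances}
A billiard trajectory is \emph{free} if it is a straight line, tangencies being allowed. The horizon is \emph{finite} if there is no free trajectory.

\begin{thm}\label{t:support}
Let $\cD$ be a Sinai billiard. Let $\mu$ be a semiclassical measure of a sequence $u_\h$ with $\norm{u_\h}=1$ and $\norm{Pu_\h}=o(\h/|\log\h|)$. Then either $\mu$ has full support in $S^*\cD$, or $\mu$ is carried by the free trajectories. In particular, if the horizon is finite, $\mu$ has full support.
\end{thm}

The second alternative cannot be omitted, since a strip of free trajectories carries ``bouncing ball'' quasimodes with $Pu_\h=\cO(\h^2)$. By odd reflection, the theorem also applies to a rectangle with obstacles removed from its interior.

\begin{cor}\label{c:control}
Let $\cD$ be a Sinai billiard, and $\Omega\subset\cD$ a nonempty open set that meets every free trajectory. For $\h$ small and $u\in H^2\cap H^1_0(\cD)$,
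$$\norm{u}_{L^2(\cD)}\leq C\norm{u}_{L^2(\Omega)}+C\frac{|\log\h|}{\h}\norm{Pu}_{L^2(\cD)}.$$
For every $t_0>0$ there is $C$ such that $\norm{u}^2\leq C\int_0^{t_0}\norm{e^{it\Delta}u}^2_{L^2(\Omega)}dt$ for all $u\in L^2(\cD)$.
\end{cor}

\begin{thm}\label{t:gap}
Consider the finite case. For $\chi\in C_c^\infty(\IR^2)$ and $\eps>0$, there exist $\gamma,k_0>0$ such that the meromorphic continuation of the outgoing resolvent satisfies
$$\norm{\chi(-\Delta-k^2)^{-1}\chi}\leq |k|^{-1+\eps}\qquad\text{for }\ \Re k\geq k_0,\ |\Im k|\leq\gamma.$$
In particular, some such half-strip contains no resonance.
\end{thm}

\subsection{The operator to be iterated}
Let $\omega=(\cos\varphi,\sin\varphi)$. The line of direction $\omega$ through $x$ has coordinates $z=(\varphi,p)\in T^*S^1$, where $p=x\wedge\omega$. A free wave is described by its \emph{density} $a\in L^2(S^1)$, and an obstacle $O$ acts on densities by its scattering matrix $S_O(k)$. The wave packet transform $\cW:L^2(S^1)\to L^2(T^*S^1)$ is an isometry. These objects are defined in Section \ref{s:def}.

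In the periodic case we add a periodic family of \emph{transparent} obstacles, disjoint from the \emph{real} ones, so that every long enough segment meets the interior of some obstacle. (Shrink a $\Gamma$-periodic configuration with finite horizon by a large integer, and discard the members that meet a real obstacle.) Transparent obstacles do not deflect lines, and $S_O=I$ for them. We fix $r_0>0$ such that all the obstacles are $10r_0$ apart, and we let $r\in[r_0/2,r_0]$. All estimates will be uniform in $r$.

The lines of direction $\varphi$ that meet $O$ form an interval $[p_-,p_+]$. The \emph{depth} of a line is $\sigma=\min(p_+-p,\,p-p_-)$. If the line misses $O$, its distance to $O$ is $-\sigma$. Let $Z_O^-$ (incoming lines) and $Z_O^+$ (outgoing lines) be two copies of $\{\sigma\geq-r\}$. Let $\cZ$ be the disjoint union of all the $Z_O^\pm$, with one $O$ in each class modulo $\Gamma$ in the periodic case. Let $\cA\subset\cZ$ be the set of incoming lines with $\sigma>0$ at a real obstacle.

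The billiard defines an area preserving map $f$ on $\cZ$. It sends $Z_O^-$ to $Z_O^+$, by reflection on $\cA$ and by the identity elsewhere. It sends a line of $Z_O^+$ to its next \emph{stop}: if $O'+\gamma$ is the next obstacle that the line approaches within distance $r$, its image is its translate by $-\gamma$, in $Z_{O'}^-$. In the finite case $\gamma=0$, and $f$ is undefined if there is no next stop.

Let $\Sigma\cap Z_O^\pm$ consist of the lines at distance exactly $r$ from $O$, or from an obstacle close enough to $O$ to be an adjacent stop. We avoid these artificial discontinuities with the cutoff $\beta=\min(1,(\h^{-1/4}\dist(\cdot,\Sigma)-1)_+)$. We define $T_k$ on $L^2(\cZ)$ as the sum of the blocks
$$\one_{Z_O^+}\cW S_O(k)\cW^*\beta\one_{Z_O^-}\qquad\text{and}\qquad\one_{f(E)}\cW e^{i\gamma\cdot\omega/\h}\cW^*\beta\one_E,$$
where $E\subset Z_O^+$ is the set of lines with a given next stop $O'+\gamma$. We put $T=T_{1/\h}$. The blocks have orthogonal domains and orthogonal ranges, so $\norm T\leq1$.

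\subsection{Estimating the norm of the product}

\begin{thm}\label{t:main}
{\rm (i)} In the periodic case, let $\cU\subset\cA$ be open and nonempty, and let $\eps>0$. There exist $\delta\in(0,\eps)$ and $K,C>0$ such that, for $\h$ small and all $n\geq0$,
$$\big\lVert\big(Te^{\lambda(\one_\cA-K\one_\cU)}\big)^n\big\rVert\leq\h^{-C}e^{\eps\delta n}\qquad\text{if }\ \Re\lambda=\delta,\ |\Im\lambda|\leq\sqrt\delta.$$
{\rm (ii)} In the finite case there exist $\delta,C>0$ such that, for $\h$ small and all $n\geq0$,
$$\norm{T_k^n}\leq\h^{-C}e^{-\delta n}\qquad\text{if }\ |k-1/\h|\leq\delta.$$
\end{thm}

In (i), every collision outside $\cU$ is amplified by $e^\delta$, and yet the product hardly grows. Absorption in $\cU$ thus causes decay at a positive rate \emph{per collision}. No decay can be expected along free trajectories.

\section{One step of the iteration\label{s:one}}

We say that a family of operators $A$, acting on functions on phase space, is \emph{carried by} a closed relation $\cC$ if, for every $N$ and all Borel sets $E,E'$ in a given compact set,
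$$\norm{\one_{E'}A\one_E}\leq C_N\big(1+\h^{-1/2}\dist(E\times E',\cC)\big)^{-N}.$$
From now on $\cC\subset\cZ\times\cZ$ is the closure of the graph of $f$, together with the \emph{diffractive} pairs: for each real $O$, the pairs $(z,z')\in Z_O^-\times Z_O^+$ with $\sigma(z)=\sigma(z')=0$. The \emph{defect} of a pair is $\df(z,z')=\h^{-1/2}\dist((z,z'),\cC)$.

\subsection{Scattering by one obstacle}
We denote by $\phi_z$ the wave packet centred at $z$, and by $B_z\psi$ the function of profile $\psi$ at scale $\sh$ around $z$. A bounded family of functions on phase space is \emph{diffuse} if its $L^2$ norm on balls of radius $\sh$ tends to $0$, uniformly in the centre.

\begin{prop}\label{p:S}
Let $O$ be real, $S=S_O(1/\h)$, and consider lines in $\{\sigma\geq-r\}$.
\begin{itemize}
\item[(a)] $\cW S\cW^*$ is carried by $\cC$.
\item[(b)] On compact subsets of $\{\sigma>0\}$, $S$ is a Fourier integral operator associated with the reflection. Also $\norm{(S-I)\cW^*\one_{\{\sigma\leq-R\sh\}}}\leq C_NR^{-N}$, and likewise for $S^*$.
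\item[(c)] If $\sigma=\sigma(z)>0$, then $|\la S\phi_z,\phi_{z'}\ra|\leq C(\sigma^{1/4}+\sh/\sigma)$.
\item[(d)] If $z=z_\h$ and $\sigma(z)/\sh$ converge, there is an orthogonal projector $\Pi$ on $L^2(\IR)$ such that $\cW(SB_z\psi-B_z\Pi\psi)$ is diffuse for all $\psi\in L^2(\IR)$.
\end{itemize}
\end{prop}

\begin{proof}
Away from the tangent lines this is geometrical optics. We work near a line tangent to $\partial O$ at $x_0$, and use the Melrose--Taylor parametrix (\cite{MT1,MT2}; see also \cite{Z90,Iv}). It provides smooth real functions $\Theta,\zeta$ of $(x,\eta)$ near $(x_0,0)$, and classical symbols $b_0,b_1$, with the following properties.
\begin{itemize}
\item At $(x_0,0)$, $\nabla_x\Theta$ is the direction of the line, $\partial_\eta\Theta=0$, and $b_0$ is elliptic.
\item On $\partial O$ we have $\zeta=\eta$ and $b_1=0$. The exterior normal derivative of $\zeta$ is positive, and the tangential derivative of $\partial_\eta\Theta$ is nonzero.
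\item If $A''(t)+tA(t)=0$, then $P$ maps
$$U_A=\big(b_0A(\h^{-2/3}\zeta)+\h^{1/3}b_1A'(\h^{-2/3}\zeta)\big)e^{i\Theta/\h}$$
to an expression of the same form, whose two symbols are $\cO(\h^\infty)$ on $\{\zeta\geq0,\ x\notin O\}$.
\end{itemize}
Let $A_\pm(t)\sim t^{-1/4}e^{\pm i(2t^{3/2}/3+\pi/4)}$ as $t\to+\infty$. Then $A_--A_+$ is a multiple of $\mathrm{Ai}(-t)$. Put $s(\eta)=(A_-/A_+)(\h^{-2/3}\eta)$ for $\eta>0$, and $s(\eta)=1$ for $\eta<0$. Let $y$ be the variable dual to $\eta$. For $g$ microlocalized close to $(\eta,y)=(0,0)$ and vanishing on $|\eta|\leq\h^{3/5}$, set
$$u=\h^{-2/3}\int U_{A_--s(\eta)A_+}(x,\eta)\,g(\eta)\,d\eta.$$
Near $x_0$, both $Pu$ and $u|_{\partial O}$ are $\cO(\h^\infty)\norm g$. For the part $\eta<0$ this comes from the rapid decay of $\mathrm{Ai}$, which also makes the normal derivative of that part negligible.

Take a cutoff $\psi$ equal to $1$ near $x_0$. On $\supp\nabla\psi$, the integral is non-stationary except near the two halves of the tangent line, where $\zeta\geq c>0$. There $U_{A_\pm}$ are WKB solutions with phases $\Theta\pm\frac23\zeta^{3/2}$. So $u$ has an incoming density $J_-g$ and an outgoing density $J_+(sg)$, with $J_\pm$ elliptic Fourier integral operators. We apply the flux formula \eqref{e:flux}. When $g$ is supported in $\eta<0$, we also apply it without the obstacle, to $u$ extended by zero. Modulo $\cO(\h^\infty)\norm g$, this gives
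\begin{equation}\label{e:normal}
SJ_-g=J_+(sg)\ \text{ if }\supp g\subset\{\eta\geq\h^{3/5}\},\qquad SJ_-g=J_-g\ \text{ if }\supp g\subset\{\eta\leq-\h^{3/5}\}.
\end{equation}
The canonical transformations of $J_\pm$ send $\{\eta=0\}$ to $\{\sigma=0\}$, so that $\eta\asymp\sigma$. They turn the reflection into $(\eta,y)\mapsto(\eta,y-2\sqrt\eta)$.

Statement (b) follows from \eqref{e:normal} and \eqref{e:fio}; for $S^*$ use time reversal. For $\eta\geq\h^{3/5}$, $s$ is $e^{-4i\eta^{3/2}/3\h}$ times a symbol of order $0$ in $\h^{-2/3}\eta$. In the variable $\eta/\sh$ this phase has second derivative $-\eta^{-1/2}$. By van der Corput's lemma, the matrix elements of $s$ between wave packets located at $\eta$ are $\cO(\eta^{1/4})$. Together with \eqref{e:fio}, this gives (c). It also gives (d), where $\Pi$ corresponds to $\one_{\{\eta<0\}}$: in the variable $\eta/\sh$, it is enough to treat profiles in the dense subspace $C_c^\infty(\IR\setminus\{0\})$.

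For (a), suppose that $\dist(E\times E',\cC)=R\sh$ with $R$ large. Since $\cC$ contains all the diffractive pairs, one of $E,E'$ lies in $\{|\sigma|\geq cR\sh\}$. By time reversal we may assume that it is $E$. By (b) and \eqref{e:normal}, we may replace $S$ by the multiplier $s$, with $E\subset\{\eta\geq cR\sh\}$.

Cut $E$ and $E'$ into strips of width $\sh$ in $\eta$. Our wave packets have compact support, so each strip interacts with boundedly many others. It suffices to treat one pair, located at $\eta_0$. Put $\theta=(\h/\eta_0)^{1/2}\geq\sh$. For $(\eta,y)\in E$ and $(\eta',y')\in E'$ in these strips,
$$|y'-y+2\sqrt{\eta_0}|\geq c'R\theta.$$
Otherwise $y'-y=-2\sqrt{\eta_1}$ with $|\eta_1-\eta_0|\leq R\sh/10$, and the pair would be too close to the graph. On a slightly larger strip, $s_0=e^{2i\sqrt{\eta_0}\,\eta/\h}s$ satisfies $|(\h\partial_\eta)^Ns_0|\leq C_N\theta^N$. After a smooth cutoff to that strip, $s_0$ is therefore uniformly within $C_NR^{-N}$ of a function with $\h$-frequencies at most $c'R\theta/4$. Moreover, up to $C_NR^{-N}$ in norm, $\cW^*\one_E$ only produces frequencies within $c'R\theta/4$ of the $y$-projection of $E$, and likewise for $E'$. This proves (a).
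\end{proof}

Define $V_1=\frac1{20}\log^+\min(\sigma/\sh,1/\sigma)$ on $\cA$, and $V_1=0$ elsewhere. For $|k-1/\h|\leq c$, the operator $T_k$ is carried by $\cC$, and its kernel satisfies
\begin{equation}\label{e:kernel}
|T_k(z',z)|\leq C\h^{-1}\min\big((1+\df(z,z'))^{-10},\,e^{-2V_1(z)}\big).
\end{equation}
For real $k$ this follows from (a) and (c), with any power of $\df$ and with $e^{-5V_1}$. For complex $k$ it then follows from the two constants theorem on a half-disc, since $S_O(k)$ is bounded and holomorphic. By the Schwarz lemma, $(T_k-T)/(k-1/\h)$ is also carried by $\cC$.

\subsection{A weighted estimate}

\begin{lem}\label{l:weight}
Let $\delta>0$ be small and $|k-1/\h|\leq\delta$. Let $g,g'$ be positive continuous functions on $\cZ$ such that $g'(z')\leq(1+\delta(1+\df(z,z'))^{20})\,g(z)$ for all $z,z'$. Then $\norm{g'T_kg^{-1}}\leq1+C\delta$ and $\norm{g'(T_k-T)g^{-1}}\leq C\delta$.
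\end{lem}

\begin{proof}
It is enough to prove $\norm{g'Ag^{-1}}\leq1+C\delta$ for a contraction $A$ carried by $\cC$. Let $E_i=\{e^{\delta i}\leq g<e^{\delta(i+1)}\}$, and define $E'_j$ from $g'$ in the same way. For $j>i$, the hypothesis gives $(1+\df)^{20}\geq c\max(j-i,e^{\delta(j-i)})$ on $E_i\times E_j'$. Hence
$$A_{ji}:=\norm{\one_{E_j'}A\one_{E_i}}\leq C(j-i)^{-3}e^{-\delta(j-i)}.$$
Put $v_i=\norm{\one_{E_i}v}$ and $v_j'=\norm{\one_{E_j'}Av}$. Pair $Av$ with its restriction to $\bigcup_{j\geq l}E_j'$, and split $v$ according to $i\geq l$ or $i<l$. Since $\norm A\leq1$, we get
$$\sum_{j\geq l}(v_j')^2\leq\sum_{i\geq l}v_i^2+2\sum_{i<l\leq j}A_{ji}v_iv_j'.$$
Multiply by $e^{2\delta l}-e^{2\delta(l-1)}$ and sum over $l$. Let $X^2=\sum e^{2\delta i}v_i^2$ and $Y^2=\sum e^{2\delta j}(v_j')^2$. As $e^{2\delta j}-e^{2\delta i}\leq2\delta(j-i)e^{2\delta j}$, we obtain $Y^2\leq X^2+C\delta XY$.
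\end{proof}

\subsection{A dispersion estimate\label{s:stairs}}
We mark on $z\in Z_O^-$ the point $x$ where it enters the $3r_0$-neighbourhood of $O$, and on $z\in Z_O^+$ the point where it leaves it. A tangent vector to $\cZ$ has coordinates $q=dx\cdot\omega^\perp$ and $\alpha=d\varphi$. Free motion over a length $l$ and reflection act on $(q,\alpha)$ by $U(l)$ and $-L(b)$, where
$$U(l)=\begin{pmatrix}1&l\\0&1\end{pmatrix},\qquad L(b)=\begin{pmatrix}1&0\\b&1\end{pmatrix}.$$
Here $b\asymp\sigma^{-1/2}$ is twice the curvature divided by the sine of the angle with $\partial O$ \cite{CM}.

Let $s$ be the arclength of the marked point along the boundary of the neighbourhood, oriented so that $q$ is a positive multiple of $ds$. We cut $\cZ$ into \emph{cells} by a grid of mesh $\asymp\sh$ in $(s,\varphi)$. A \emph{staircase} is a union of cells, in a small chart, which are totally ordered for the product order.

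\begin{lem}\label{l:stairs}
Let $E$ be a staircase and $R\geq1$. Consider the pairs $(z,z')$ with $z\in E$ and $\df(z,z')\leq R$. The points $z'$ are covered by $CR^2$ staircases. If $z'$ is confined to one cell, the points $z$ are covered by $CR^2$ cells.
\end{lem}

\begin{proof}
Cut $\cC$ into finitely many small pieces, each of one type: free motion, reflection or diffraction. Let $(\Delta,\Delta')$ be the difference of two points of one piece. We claim that if $\Delta$ is within $\varrho$ of the cone $\{\Delta s\,\Delta\varphi\geq0\}$, then $\Delta'$ is within $C\varrho$ of this cone, and $|\Delta|\leq C(|\Delta'|+\varrho)$.

For free motion this follows from the form of $U(l)$ and the mean value theorem. A piece of either other type lies in a surface on which $(\varphi,\varphi')$ are smooth coordinates, up to and including tangency. On its tangent vectors $q'\alpha'-q\alpha\geq l\alpha^2+l'(\alpha')^2$, where $l,l'\geq3r_0$ are the distances from the marked points to the points of contact. (For diffraction, $q=-l\alpha$ and $q'=l'\alpha'$.) So on a small piece there are constants $c_1,c_2,c>0$ with
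$$c_2\,\Delta s'\Delta\varphi'-c_1\,\Delta s\,\Delta\varphi\geq c(|\Delta|^2+|\Delta'|^2).$$
The claim follows, because $\Delta s\,\Delta\varphi\geq-\varrho|\Delta|$.

Take $\varrho=CR\sh$. The second assertion is then immediate. For the first, fix a piece, and sort the cells of the points $z'$ by the residues of their two indices modulo a large multiple of $R$. Each class is totally ordered. If $R\sh$ is not small the lemma is trivial, as there are $\cO(\h^{-1})$ cells.
\end{proof}

\begin{prop}\label{p:disp}
There is $C_0$ such that $\norm{(T_km)^n}\leq\h^{-C_0}e^{C_0n}$ for all $n$, all $|k-1/\h|\leq c$, and all functions $m$ with $|m|\leq2e^{V_1}$.
\end{prop}

\begin{proof}
Let $\norm v_*$ be the infimum of $\sum c_i$ over all bounds $|v|\leq\sum c_i\one_{E_i}$, with $c_i\geq0$ and $E_i$ staircases. By \eqref{e:kernel}, the kernel of $T_km$ is at most $C\h^{-1}(1+\df)^{-5}$. By Lemma \ref{l:stairs}, the part where $1+\df\asymp R$ has norm $\cO(R^{-1})$ for $\norm\cdot_*$. Summing over dyadic $R$ gives $\norm{T_kmv}_*\leq C\norm v_*$. Finally $\norm v_{L^2}\leq C\norm v_*$ and $\norm{T_kmv}_*\leq C\h^{-2}\norm v_{L^2}$.
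\end{proof}

\section{Proof of Theorem \ref{t:main}: a stationary state\label{s:stat}}

In this section and the next we assume that Theorem \ref{t:main} is false. All limits are taken along a sequence $\h\to0$, from which we freely extract subsequences.

\subsection{Construction}

\begin{prop}\label{p:stat}
There are numbers $\delta\to0$, unit vectors $v\in L^2(\cZ)$, and stationary random sequences $(z_t)_{t\in\IZ}$ in $\cZ$, each $z_t$ having law $\nu=|v|^2dz$, with the following properties. We write $\df_t=\df(z_t,z_{t+1})$.
\begin{itemize}
\item[(S1)] $Tv=\kappa v+o(1)$, with $|\kappa|=1$.
\item[(S2)] $\IE\log(1+\delta\df_0^{10})\leq C\delta$.
\item[(S3)] $\int V_1d\nu\leq C$.
\item[(S4)] In the periodic case, $\nu(\cU)\to0$ and $\nu(\cA)\geq\eps/2$.
\end{itemize}
\end{prop}

\begin{proof}
Let $j\to\infty$ and $\delta=1/j$. In case (i) we fix a large constant $B$, and use the failure of the theorem with $(B\delta,j,j)$ in place of $(\delta,K,C)$. We put $m_0=e^{\lambda(\one_\cA-j\one_\cU)}$, $k=1/\h$ and $b=\eps B$. In case (ii) we put $m_0=1$ and $b=-1$. In both cases there are $\h\leq1/j$ and $n$ with $\norm{(T_km_0)^n}\geq\h^{-j}e^{b\delta n}$.

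\medskip\noindent\emph{Step 1: damping the grazing collisions.}
Apply the three lines theorem to $e^{n\tau^2}(T_km_0e^{\tau V_1})^n$ on the strip $-\delta\leq\Re\tau\leq1$, using Proposition \ref{p:disp} on the right edge. There is $\tau$ with $\Re\tau=-\delta$ such that, for $m=m_0e^{\tau V_1}$,
$$e^{-n(\Im\tau)^2}\norm{(T_km)^n}\geq\h^{1-j}e^{(b-C_0-3)\delta n}.$$
As $\norm{T_km}\leq e^{\cO(\delta)}$, this forces $\Im\tau=\cO(\sqrt\delta)$. By Cauchy's formula, either $T_km$ has spectrum of modulus at least $e^{(b-C_0-3)\delta}$, or its resolvent is large on the circle of that radius. We thus obtain a unit vector $w$ and a number $\kappa$ with
$$\norm{T_kmw-\kappa w}\leq\h^{j-2},\qquad\log|\kappa|\geq(b-C_0-3)\delta,\qquad|\kappa|\to1.$$
Write $|m|=e^{-\delta V}$. Then $V=V_1+B(j\one_\cU-\one_\cA)$ in case (i), and $V=V_1$ in case (ii).

\medskip\noindent\emph{Step 2: a coupling.}
Let $c=\delta^{-1}\log(1+\delta\df^{10})$. Call a pair of continuous functions \emph{admissible} if $G'(z')-G(z)\leq c(z,z')$ for all $z,z'$. By Kantorovich duality, the supremum of $\int(G'-G)d\nu$ over admissible pairs is the least value of $\IE\,c$ over the couplings of a probability measure $\nu$ with itself.

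Replacing $G$ by $\sup_{z'}(G'-c)$, and then $G'$ by $\inf_z(G+c)$, increases $G'-G$. For fixed $\h$ the pairs so obtained are equicontinuous. To each we associate $(\rho,\rho')=(e^{2\delta G},e^{2\delta G'})$, after adding a common constant to $G,G'$ so that $\int\rho|mw|^2=1$. Let $\mathcal R\subset C(\cZ)^2$ be the closed convex hull of these $(\rho,\rho')$. It is compact, and its elements are positive and satisfy
\begin{equation}\label{e:rho}
\rho'(z')\leq(1+\delta\df(z,z')^{10})^2\rho(z).
\end{equation}
Put $\nu=\rho|mw|^2$ and $\nu'=\rho'|\kappa w|^2$. Since $\norm{mw}\geq1/2$, \eqref{e:rho} gives $\rho'\leq C\h^{-10}$. Lemma \ref{l:weight} then gives $\int\nu'\leq1+C_1\delta$, with $C_1$ independent of $B$. Consider
$$\Psi(\rho,\rho';G,G')=\int(G'-G+V)\,\nu+\frac{\log|\kappa|}\delta+\frac1{2\delta}\int(\sqrt\nu-\sqrt{\nu'})^2.$$
If $(\rho,\rho')$ is associated with $(G,G')$, the first two terms add up to $\frac1{2\delta}\int\nu\log(\nu'/\nu)$. Since $\log x\leq x-1-(\sqrt x-1)^2$, we then have $\Psi\leq C_1$.

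The function $\Psi$ is convex and continuous in $(\rho,\rho')$, and affine in $(G,G')$. By the minimax theorem, there is one $(\rho,\rho')\in\mathcal R$ for which $\Psi\leq C_1$ for all admissible pairs. The corresponding $\nu$ has a coupling with itself such that
$$\IE\,c+\int V\nu+\frac1{2\delta}\int(\sqrt\nu-\sqrt{\nu'})^2\leq C_0+C_1+3-b.$$
Let $(z_t)$ be the stationary Markov chain defined by this coupling. With $B=2(C_0+C_1+3)/\eps$ we obtain (S2), (S3) and (S4). We also obtain $\int(\sqrt\nu-\sqrt{\nu'})^2\to0$.

\medskip\noindent\emph{Step 3: the state.}
By (S3) and (S4), $m\to1$ in $\nu$-probability. Hence $\rho'/\rho\to1$ in $\nu$-probability, and $v_0:=\sqrt\rho\,mw=\sqrt{\rho'}\,w+o(1)$. By \eqref{e:rho} and Lemma \ref{l:weight}, the holomorphic function
$$\Phi(\tau)=\bar\kappa\,\la(\rho')^{\tau/2}T\rho^{-\tau/2}v_0,v_0\ra$$
is bounded by $1+o(1)$ for $0\leq\Re\tau\leq2$, and $\Phi(1)=1+o(1)$. By Poisson's formula, $\Phi(iy)=1+o(1)$ for some $y\in[-1,1]$. As $T$ is a contraction, $v=\rho^{-iy/2}v_0$ satisfies (S1), with $\kappa$ replaced by $\kappa/|\kappa|$.
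\end{proof}

By (S2) the variables $\df_t$ are tight. By (S1), $\beta v=v+o(1)$. Because of the cutoff $\beta$, $Tv$ lies in the range of $\cW$ up to $\cO(\h^\infty)$. So $v=\cW a+o(1)$, where $a=\cW^*v$ on each component of $\cZ$.

\subsection{Grazing rays are negligible}
The next two lemmas are needed because a periodic trajectory may be tangent to an obstacle.

\begin{lem}\label{l:diffuse}
The family $v$ is diffuse.
\end{lem}

\begin{proof}
We work in the Hilbert space $\cH$ of bounded families in $L^2(\cZ)$, modulo those that tend to $0$ along a fixed nonprincipal ultrafilter. In $\cH$ we have $Tv=\kappa v$. A \emph{site} is a family $z=z_\h$ modulo $\cO(\sh)$, at distance $\gg\sh$ from $\partial\cZ$. The spaces $\cH_z=\{\cW B_z\psi:\psi\in L^2(\IR)\}$ of different sites are orthogonal. If $v$ is not diffuse, we may assume that $\la v,\psi_0\ra\neq0$ for some $\psi_0$ in some $\cH_z$.

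By Proposition \ref{p:S}, for $\psi\in\cH_z$ we have $T\psi=T_0\psi+\psi'$, with $\psi'$ diffuse. The operator $T_0$ is zero on $\cH_z$ if $\beta(z)\to0$, or if $z\in\cA$ and $\sh\ll\sigma(z)\ll1$, or if $f(z)$ is undefined. Otherwise it maps $\cH_z$ into the space of a single site. It is then a metaplectic operator, or the projector $\Pi$ of (d), times a scalar of modulus at most $1$.

We claim that $T^n\psi'$ is diffuse for every $n$. By Lemma \ref{l:stairs}, up to an arbitrarily small error, $\psi'$ is supported in a union $E$ of boundedly many staircases. Let $\chi$ be a bounded family supported in one cell. Up to an arbitrarily small error, $(T^*)^n\chi$ is supported in the set $E'$ of points from which this cell is reached in $n$ steps of bounded defect. Apply the first assertion of Lemma \ref{l:stairs} forwards from $E$, and then the second one backwards from the cell. This shows that $E\cap E'$ is covered by boundedly many cells. So $\la\psi',(T^*)^n\chi\ra=0$ in $\cH$, which proves the claim.

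It follows that $\la T^n\psi_0,\psi_0\ra=\la T_0^n\psi_0,\psi_0\ra$. By the mean ergodic theorem, the Ces\`aro limit of $\bar\kappa^n\la T^n\psi_0,\psi_0\ra$ is nonzero. So the site of $\psi_0$ is periodic under $T_0$, and the return operator has an eigenvalue of modulus $1$. An eigenvector loses no norm, so it is unaffected by the projectors $\Pi$. It is thus an $L^2$ eigenfunction of the quantization of an affine symplectic map. The linear part $M$ of this map is, up to sign, a product of matrices $U(l)$ and $L(b)$, so $\norm{M^n}\to\infty$. The matrix elements of the $n$-th power between gaussians are $\cO(\norm{M^n}^{-1/2})$. The powers tend weakly to $0$, and there is no such eigenfunction.
\end{proof}

\begin{lem}\label{l:graze}
At real obstacles, $\lim_{R\to\infty}\limsup_{\h\to0}\nu\{-R\sh\leq\sigma\leq1/R\}=0$.
\end{lem}

\begin{proof}
The incoming and outgoing depths are comparable on $\cC$, so we need only consider incoming lines. The range $R\sh\leq\sigma\leq1/R$ is handled by (S3). It remains to show, for fixed $R$, that the event $\mathcal E_t$ that $z_t$ is incoming at a real obstacle with $|\sigma|\leq R\sh$ has probability tending to $0$.

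Fix $n\geq1$. Suppose that $\mathcal E_0$ and $\mathcal E_n$ occur, and that $\df_0,\dots,\df_{n-1}\leq R'$. The curve $\{\sigma=0\}$ is increasing in $Z_O^+$ and decreasing in $Z_O^-$, with slope bounded away from $0$ and $\infty$. So $z_1$ lies in a fixed union of boundedly many staircases, and by Lemma \ref{l:stairs} so does $z_n$. A staircase meets the incoming strip $|\sigma|\leq R\sh$ in boundedly many cells. By Lemma \ref{l:diffuse} and the tightness of the defects, $\IP(\mathcal E_0\cap\mathcal E_n)\to0$. By stationarity, $N\,\IP(\mathcal E_0)\leq1+o(1)$ for every $N$.
\end{proof}

Consequently, for each $t$, the variables $df(z_t)$ and $\h^{-1/2}(z_{t+1}-f(z_t))$ are tight, and any limit of $(z_t)$ is a billiard trajectory. In the finite case this trajectory never escapes, so $\nu(\cA)\geq c>0$. In that case we \emph{define} $\cU\subset\cA$ as the open set of lines whose reflected ray meets no further obstacle. In both cases $\nu(\cU_K)\to0$ for each $K$, where $(\cU_K)$ is an exhaustion of $\cU$ by compact sets.

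We shall use one fact from the ergodic theory of billiards.
\begin{itemize}
\item[(E)] Consider a $C^2$ curve in $\cA$ whose tangent vectors satisfy $q\neq0$ and $q\alpha\geq0$. Then some interior point of it reaches $\cU$ along a trajectory without tangency.
\end{itemize}
In the periodic case, this follows from the equidistribution of unstable curves \cite[Chapter 7]{CM}, since tangencies affect only countably many points of the curve. In the finite case, repeat the obstacles along a large lattice, and take a trajectory that visits another copy.

\section{End of the proof of Theorem \ref{t:main}\label{s:end}}

From now on $\IP$ is the law of $(z_t)$ conditioned on $z_0\in\cA$. Let $t_j$, $j\in\IZ$, be the successive times in $\cA$, with $t_0=0$. We call them \emph{collisions}, and put
$$\zeta_j=z_{t_j},\qquad\sigma_j=\sigma(\zeta_j),\qquad n_j=t_{j+1}-t_j.$$
The law $\IP$ is invariant under $j\mapsto j+1$, and $\IE\,n_0\leq C$ by Kac's lemma. Let $F$ be the first return map of $f$ to $\cA$.

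\subsection{Unlikely events}
Lift $(z_t)$ to the plane, using at each step the translation attached to a nearest point of $\cC$. Put $M_j=U(l_j')L(b_j)U(l_j)$. Here $b_j$ belongs to the reflection of $\zeta_j$, and $l_j,l_j'$ are the distances from its point of impact to the marked points of $\zeta_j$ and $\zeta_{j+1}$. For a true trajectory, $dF=-M_j$.

Let $J_{i,j}$ be the upper left entry of $M_{j-1}\cdots M_i$, and $J_j=J_{0,j}$. The entries of $M_j$ are positive, its two columns are comparable, and its first row dominates the second up to a constant. So $J_{i,j}$ is comparable to the norm of the product, and for some $\Lambda>1$,
\begin{equation}\label{e:J}
J_{j,j+1}\geq\Lambda,\qquad J_{i,j}J_{j,l}\leq J_{i,l}\leq CJ_{i,j}J_{j,l}.
\end{equation}

Let $\psi_K(x)=\sqrt x\,\one_{\{x\leq K\}}$. Let $\omega_j\geq0$ and $s_j>0$ be functions of the sequence shifted to its $j$-th collision. Stationarity and \eqref{e:J} give
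\begin{equation}\label{e:transport}
\IE\sum_{j\geq0}\omega_j\,\psi_K\big(\sh J_j/s_j\big)=\IE\Big[\omega_0\sum_{j\geq0}\psi_K\big(\sh J_{-j,0}/s_0\big)\Big]\leq C_K\,\IE\,\omega_0.
\end{equation}
We apply this to
\begin{multline*}
\Xi_{K,\eps}=\sum_{j\geq0}\Big[\one_{\{\sigma_j<\eps\}}\psi_K\big(\sh J_j/\sigma_j\big)+\one_{\{\zeta_j\in\cU_K\}}\psi_K\big(\sh J_j\big)\\
+\one_{\{n_j>1/\eps\}}\sqrt{n_j}\,\psi_K\big(\sh J_j/\sqrt{\sigma_j}\big)\Big],
\end{multline*}
where $\eps$ now denotes a free small parameter. With Lemma \ref{l:graze}, we see that the event $\cB_{K,\eps}=\{\Xi_{K,\eps}\geq1/K\}$ satisfies
\begin{equation}\label{e:B1}
\lim_{\eps\to0}\limsup_{\h\to0}\IP(\cB_{K,\eps})=0.
\end{equation}

Let $N_K$ be the number of pairs $j\geq0$, $t\in(t_j,t_{j+1}]$, such that $z_t$ is incoming at a real obstacle and
$$K^{-1}\leq\frac{|\sigma(z_t)|}{\sh J_j\sigma_j^{-1/2}(t-t_j)}\leq K.$$
The argument of \eqref{e:transport} gives $\IE N_K\leq C_K\IE\,n_0$, so $N_K$ is tight.

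Let $\cB_R$ be the event that $\df_t>\sqrt R\,(1+t)e^{t\sqrt\delta}$ for some $t\geq0$. Its probability is at most $C$ times the unconditioned mean number of $t\geq0$ with $\sqrt R\,(1+t)e^{t\sqrt\delta}<\df_0$. If $\delta\df_0^{10}\leq1$, this number is at most $R^{-5}\df_0^{10}$. Otherwise it is at most $C\delta^{-1/2}|\log\delta|\log(1+\delta\df_0^{10})$. By (S2),
\begin{equation}\label{e:B2}
\limsup_{\h\to0}\IP(\cB_R)\leq CR^{-5}.
\end{equation}
By \eqref{e:B2} and the maximal ergodic inequality, the following variable is tight:
$$H=\sup_{j\geq1}\frac{t_j}j+\sup_{t\geq0}\frac{\df_t}{(1+t)e^{t\sqrt\delta}}.$$

Finally, let $(z_t')$ be an independent copy of the sequence, with law $\IP'$. For an event $\cB$, put
$$\mathsf m(\cB,i,R)=\frac{\IP'\big(\cB\text{ occurs and }|z_0'-F^i\zeta_0|\leq R\sh\big)}{\h|v(\zeta_0)|^2}.$$
The density of $\zeta_0$ is at most $C|v|^2$, and $F$ is injective and preserves area. Therefore
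\begin{equation}\label{e:m}
\IE\,\mathsf m(\cB,i,R)\leq CR^2\,\IP(\cB).
\end{equation}

\subsection{Magnifying the state}
For any $w\in L^2$, Fubini's theorem gives
\begin{equation}\label{e:fubini}
\IE\int_{\IR^2}\frac{|w(z_t+\sh\,\varsigma)|^2}{|v(z_t)|^2}\,\frac{d\varsigma}{(1+|\varsigma|)^3}\leq C\norm w^2.
\end{equation}
Let $G_t=B_{z_t}^*a/(\sh\,|v(z_t)|)$. By \eqref{e:fubini} with $w=\cW a$, the $G_t$ are tight in a weighted Sobolev space of tempered distributions. Their limits are nonzero, because $|\cW a(z_t)|/|v(z_t)|\to1$ in probability.

By (S1), Proposition \ref{p:S}(b) and Lemma \ref{l:graze}, with probability arbitrarily close to $1$, the density $a$ near $z_{t+1}$ is obtained from the density near $z_t$ by a unitary Fourier integral operator. The error is small in $L^2$, hence negligible in $G_{t+1}$ by \eqref{e:fubini}. So, in the limit, $G_{t+1}$ is a multiple of the image of $G_t$ under the quantization of the affine map
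$$\varsigma\mapsto df(z_t)\varsigma-\h^{-1/2}(z_{t+1}-f(z_t)).$$
The multiple is finite and nonzero, since both limits are nonzero.

We have introduced countably many tight random variables (take $K$ and $1/\eps$ integers, and $R$ a power of $2$). We may assume that they converge jointly in law, and by Skorokhod's theorem that they converge almost surely. The limit of the sequence of data attached to the collisions is stationary in $j$.

The limit matrices $M_j$ have an unstable line with $0\leq\alpha/q\leq C$, and a stable line with $-C\leq\alpha/q\leq-c$. At the $j$-th collision we use symplectic linear coordinates $(x,\xi)$ along these two lines, the $x$-axis being spanned by a unit unstable vector $\bu_j$. Let $g_j\in\mathcal S'(\IR_x)$ be the limit of $G_{t_j}$ in the corresponding representation, and let
$$X_j=\supp g_j,\qquad Y_j=\supp\hat g_j.$$
In these coordinates $dF^j$ becomes $(x,\xi)\mapsto(\lambda_jx,\xi/\lambda_j)$, with $|\lambda_j|\asymp J_j$. Up to a constant, $g_{j+1}$ is obtained from $g_j$ by a dilation and a phase space translation $\mathbf t_j$. We have $|\mathbf t_0|\leq Cn_0\sigma_0^{-1/2}\sum_{0\leq t<n_0}\df_t$. So $\IE\log^+|\mathbf t_0|<\infty$, by (S2), (S3) and Fatou's lemma. It follows that
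\begin{equation}\label{e:Y}
Y_0=\lambda_j(Y_j+y_j),\qquad|y_j|\leq C\sum_{0\leq i<j}\Lambda^{i-j}|\mathbf t_i|,
\end{equation}
and that the family $(y_j)_{j\geq0}$ is tight.

\begin{lem}\label{l:follow}
The following holds almost surely. Let $x\in X_0$ and $\eta>0$. For every large enough $i$ and every $K$, there is $\eps>0$ such that, for all small $\h$, some sequence $(z_t')_{t\geq0}$ satisfies
$$|z_0'-F^i(\zeta_0+\sh\,x\bu_0)|\leq\eta\sh J_i,\qquad\df_t'\leq C_x\sqrt{J_i}\,(1+t)e^{t\sqrt\delta},\qquad\Xi_{K,\eps}(z')<1/K.$$
\end{lem}

\begin{proof}
Choose a test function $\psi$, supported very close to $x$, with $\la g_0,\psi\ra\neq0$. Let $g^{(i)}$ and $\psi^{(i)}$ be the unitary dilates of $g_0$ and $\psi$ by $\lambda_i$. Up to a phase, $g^{(i)}$ is the limit of the magnification of $a$ at $F^i\zeta_0$, normalized by $\sh\,|v(\zeta_0)|$.

Let $D$ be the disc of centre $\lambda_ix\bu_i$ and radius $\eta J_i/2$. Outside $D$, the wave packet transform of $\psi^{(i)}$ is $\cO((J_i+|\varsigma|)^{-\infty})$, while that of $g^{(i)}$ grows at most polynomially in $J_i+|\varsigma|$. Since $\la g^{(i)},\psi^{(i)}\ra=\la g_0,\psi\ra$, the $L^2(D)$ norm of the transform of $g^{(i)}$ is bounded below for large $i$. So, as $\h\to0$, the sequences satisfying the first condition have $\IP'$-measure at least $c\h|v(\zeta_0)|^2$, with $c>0$ independent of $i$.

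They start within $R\sh$ of $F^i\zeta_0$, for a power of two $R$ with $J_i\leq R\leq C_xJ_i$. Write $\mathsf m_\infty$ for the limit of $\mathsf m$. By \eqref{e:B2}, \eqref{e:m} and Fatou's lemma,
$$\sum_i\sum_{R\geq\Lambda^i}\mathsf m_\infty(\cB_R,i,R)<\infty$$
almost surely. So the term that concerns us is less than $c/3$ for large $i$. By \eqref{e:B1}, almost surely $\inf_\eps\mathsf m_\infty(\cB_{K,\eps},i,R)=0$ for all $K,i,R$. For suitable $\eps$, some of our sequences therefore avoid both $\cB_R$ and $\cB_{K,\eps}$.
\end{proof}

\subsection{A gap in the support}

\begin{prop}\label{p:gap}
Almost surely $X_0\neq\IR$ and $Y_0\neq\IR$.
\end{prop}

\begin{proof}
We treat $X_0$. The statement for $Y_0$ follows by reversing time, with $f(\cU)$ in place of $\cU$ in the periodic case, and rays coming from infinity in the finite case. We fix a sample for which all the above holds, so the argument is now deterministic.

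\medskip\noindent\emph{The beam.}
Follow in the plane the true billiard trajectories of the lines $\zeta_0+\sh\,x\bu_0$, $|x|\leq R$. At each successive stop $t$ of the central trajectory, let $\bb_t(x)$ be the incoming line, and $\ell_t$ the length of the curve $\bb_t$. Fix a small $\eps_0\ll r_0$. We halt at the first stop $\tau=\tau(R)$ where one of the following happens:
\begin{itemize}
\item[(H1)] $\ell_t\geq\eps_0$;
\item[(H2)] the obstacle is real, and $\sigma$ vanishes somewhere on $\bb_t$;
\item[(H3)] $\bb_t\subset\cA$, and the sum of $\ell/\min_\bb\sigma$ over the collisions so far, this one included, exceeds $\eps_0$.
\end{itemize}
Before $\tau$ all the trajectories of the beam hit the same obstacles. By Lemma \ref{l:graze}, the number of collisions before $\tau$ tends to infinity as $\h\to0$. We write $\ell_{(j)}$ for the length at the $j$-th collision.

At that collision, the entries of $dF$ vary along the beam by factors $1+\cO(\ell_{(j)}/\min\sigma+\ell_{(j+1)})$. These errors have a bounded sum up to $\tau$. Moreover $\norm{d^mF}\leq C\norm{dF}\sigma^{1-m}$ for $m\leq3$. The chain rule and \eqref{e:J} give, for $t\leq\tau$,
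\begin{equation}\label{e:beam}
|\partial_x\bb_t|\asymp\ell_t/R,\qquad|\partial_x^m\bb_t|\leq C\ell_t/R^m\quad(m\leq3).
\end{equation}
With $J_j$ and $\sigma_j$ computed along any trajectory of the beam,
\begin{equation}\label{e:length}
\ell_{(j)}\asymp R\sh J_j,\qquad\ell_t\asymp l\,\sigma_j^{-1/2}\ell_{(j)}
\end{equation}
at a stop reached after a flight of length $l$ from the $j$-th collision. Where $|\sigma|$ is small, $d\sigma=\pm(q+l\alpha)$ with $l\asymp1$. Since $q\alpha\geq0$ on the beam, we have there
\begin{equation}\label{e:transv}
|\partial_x\sigma(\bb_t(x))|\asymp\ell_t/R.
\end{equation}

\medskip\noindent\emph{Tracking.}
Let $|x|\leq(1-\theta)R$. Consider a sequence $z'$ that starts within $\eta\ell_{(i)}$ of the trajectory $x$ at its $i$-th collision. Suppose that its defects, from collision $j$ of the beam to the next one, add up to at most $\eta_j\ell_{(j)}/\sh$. We claim that if $\bar\eta=\eta+\sum\eta_j\leq c\theta$, then up to $\tau$ the sequence has the same collisions as the beam, and stays within $C\bar\eta\ell_t$ of $\bb_t(x)$.

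This is proved by induction. At a real stop before $\tau$, \eqref{e:transv} gives $|\sigma(\bb_t(x))|\geq c\theta\ell_t$. So the point of $\cC$ nearest to the step of $z'$ is not diffractive, and it is a reflection exactly when the beam reflects. The difference $\Delta_j$ between $z'$ and the trajectory therefore satisfies
$$|\Delta_{j+1}-dF\,\Delta_j|\leq C\norm{dF}\big(|\Delta_j|^2/\sigma_j+\eta_j\ell_{(j)}\big),$$
and similarly at intermediate stops. By \eqref{e:J} and \eqref{e:length},
$$\frac{|\Delta_j|}{\ell_{(j)}}\leq C\bar\eta+C\sum_{i\leq j'<j}\frac{\ell_{(j')}}{\sigma_{j'}}\Big(\frac{|\Delta_{j'}|}{\ell_{(j')}}\Big)^2,$$
which closes the induction. Comparing entries as above also gives $J_{j-i}(z')\asymp J_j/J_i$.

Our own sequence $(z_t)$ satisfies the hypothesis with $x=0$, $i=0$ and $\bar\eta\leq C_H/R$. Indeed $t_j\leq Hj$ and $\delta\to0$, so its defects between collisions $j$ and $j+1$ add up to at most $C_H\Lambda^{j/4}$. We fix $R_0$ so large that $(z_t)$ tracks the central trajectory with very small $\bar\eta$, for all $R\in[R_0,2R_0]$. It follows that $\tau$ is finite, and that the beam travels a distance $\cO(H(j+1))$ until it reaches collision $j+1$ or halts.

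For the sequences of Lemma \ref{l:follow} with $|x|<R$, we then have $\eta_j\leq C\sqrt{J_i}\Lambda^{j/4}/J_j$. So $\sum_{j\geq i}\eta_j\to0$ as $i\to\infty$. These sequences therefore track the trajectory $x$ with arbitrarily small $\bar\eta$.

\medskip\noindent\emph{The halting stop.}
Pass to a subsequence along which, for each rational $R\in[R_0,2R_0]$, the reason for halting is fixed and the quantities below have limits. In each of four cases we find $x\in(-R,R)$ with the following property: every sequence tracking $x$ closely enough from collision $i$ has $\Xi_{K,\eps}\geq1/K$ for small $\h$, where $K$ depends on $i$ but not on $\eps$. By Lemma \ref{l:follow}, such an $x$ is not in $X_0$. Primes refer to the tracking sequence, and constants may now depend on $i$, $R$ and $x$.

\smallskip
\emph{Case 1: $\ell_\tau\to0$ and {\rm(H3)} holds.} Take $x=0$. By \eqref{e:transv}, the ratios $\ell_{(j)}/\sigma'$ are bounded above up to $\tau$, and by (H3) their sum is bounded below. The collisions with $j<i$, or with $\sigma'\geq\eps$, contribute $o(1)$. So the first term of $\Xi_{K,\eps}$ is bounded below.

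\smallskip
\emph{Case 2: $\ell_\tau\to0$, {\rm(H2)} holds, and the parameter of the tangent line has a limit in $(-R,R)$.} Take $x$ strictly on the side of this limit where the lines hit the obstacle. By \eqref{e:transv}, the sequence has a collision at $\tau$ with $\sigma'\asymp\ell_\tau\asymp\sh J'$, and $\sigma'\to0$. Again the first term is bounded below.

\smallskip
\emph{Case 3: $\ell_\tau\not\to0$, and the length $l$ of the flight from the last collision before $\tau$ tends to infinity.} Take $x=0$. At that collision $n'\geq cl$, and $\sh J'/\sqrt{\sigma'}\asymp1/l$ by \eqref{e:length}. The third term is bounded below.

\smallskip
\emph{Case 4: $\ell_\tau\not\to0$, and $l$ is bounded.} At the last collision before $\tau$ we have $\ell_{(j)}\leq\eps_0\sigma_j$ and $\ell_\tau\asymp\ell_{(j)}\sigma_j^{-1/2}$. So $\ell_{(j)}$ and $\sigma_j$ are bounded below. By \eqref{e:beam}, the beam at this collision converges to a curve to which (E) applies. Take the point $x$ given by (E). The errors of the sequence remain small for any bounded number of further steps. By continuity it has a collision in some $\cU_K$, with $\sh J'\asymp1$. The second term is bounded below.

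\smallskip
Suppose that none of these cases occurs for any $R$. Then for every rational $R\in[R_0,2R_0]$, we have $\ell_\tau\to0$ and (H2) holds, with a tangent line whose parameter tends to $\pm R$. By \eqref{e:transv} a short beam contains at most one tangent line. So finitely many distinct values of $R$ give distinct stops $\tau(R)$ when $\h$ is small. At each of these stops, our sequence $(z_t)$ has $|\sigma|\asymp\ell_\tau$. By \eqref{e:length} they are all counted by $N_K$, for some $K$ depending only on $R_0$. Thus $N_K\to\infty$, which is false.
\end{proof}

\subsection{Conclusion}
Beurling's gap theorem \cite[Chapter VII]{Ko} reads as follows. Let a finite complex measure on $\IR$ vanish on disjoint intervals $(a_j,b_j)$, $0<a_1<b_1<a_2<\cdots$, with $\sum(b_j-a_j)^2/a_j^2=\infty$. If its Fourier transform vanishes on an interval, then the measure is zero. When $b_j-a_j\to\infty$, the theorem extends to tempered distributions. Indeed, convolving a distribution and then its Fourier transform with test functions of small support gives a Schwartz function with slightly smaller gaps.

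The law of $Y_j$ does not depend on $j$, and $Y_j\neq\IR$ almost surely. So there is $K$ such that, for each $j$, with probability at least $1/2$, we have $|y_j|\leq K$ and $Y_j$ misses an interval of length $1/K$ inside $[-K,K]$. With probability at least $1/2$ this happens for infinitely many $j$. By \eqref{e:Y}, $\hat g_0$ then vanishes on a sequence of intervals that tend to infinity, and whose lengths are comparable to their distances to the origin. By Proposition \ref{p:gap}, $g_0$ vanishes on an interval. Hence $g_0=0$, a contradiction. This proves Theorem \ref{t:main}.\qed

\section{Applications\label{s:appl}}

\subsection{From waves to the operator $T_k$}
Let $u$ be bounded in $L^2_{\rm loc}$ and vanish on $\partial\cD$, with $P_ku=\cO(\h\eps_\h)$ and $\eps_\h\to0$. In the periodic case we take $k=1/\h$. In the finite case we assume that $k-1/\h\to0$ and that $u$ is outgoing.

By Section \ref{s:def}, $u$ has incoming and outgoing densities $a_O^\mp$ on the lines that pass within $2r_0$ of $O$. They satisfy the following relations, microlocally and up to $\cO(\eps_\h+\h)$. First, $a_O^+=S_O(k)a_O^-$. Second, the density is unchanged between two stops, and a translation by $-\gamma$ multiplies it by $e^{i\gamma\cdot\omega/\h}$. Third, in the finite case $a_O^-=0$ on the lines with no previous stop.

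By averaging over $r\in[r_0/2,r_0]$, we can choose $r$ so that $|\cW a_O^\pm|^2$ has mass $\cO(\h^{1/4})$ within $2\h^{1/4}$ of $\Sigma$. Then $w=\one_\cZ(\cW a_O^\pm)$ satisfies
\begin{equation}\label{e:w}
T_kw=w+\cO(\eps_\h+\h^{1/8}).
\end{equation}

If $w\to0$, then $u\to0$ in $L^2_{\rm loc}$. Away from the boundary this follows from the representation by densities, and from ellipticity off the energy shell. Near $\partial O$ it follows from the resolvent estimate for the single obstacle $O$, applied to a cutoff of $u$.

\subsection{Proof of Theorem \ref{t:support}}
We have $\norm w\asymp1$, and we normalize $w$. By \eqref{e:w}, we can choose $n$ with $n/|\log\h|\to\infty$ and $n\norm{Tw-w}\to0$. Then $T^jw$ and $(T^*)^jw$ equal $w+o(1)$, uniformly for $j\leq n$.

Along a segment that meets no real obstacle, $\mu$ is a constant times the product of arclength and the limit of $|w|^2dz$. Suppose that $\mu$ does not have full support. The complement of its support is open and invariant, so there is a nonempty open set $\cU\subset\cA$ with $\int_\cU|w|^2\to0$. Given $\eps>0$, take $\delta,K$ from Theorem \ref{t:main}(i). Put $V=\one_\cA-K\one_\cU$ and
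$$\Phi(\lambda)=e^{n\lambda^2}\la(Te^{\lambda V})^nw,w\ra.$$
On $\Re\lambda=0$ we have $|\Phi|\leq1$. On $\Re\lambda=\delta$ we have $|\Phi|\leq\h^{-C}e^{2\eps\delta n}$: use the theorem if $|\Im\lambda|\leq\sqrt\delta$, and $\norm{Te^{\lambda V}}\leq e^\delta$ otherwise. For fixed small $x>0$, the three lines theorem gives $|\Phi(x/n)|\leq e^{2\eps x+o(1)}$. On the other hand, expanding the product,
$$\Phi(x/n)=1+x\int V|w|^2+\cO(K^2x^2)+o(1).$$
Let $\h\to0$, and then $x\to0$. We get $\limsup\int_\cA|w|^2\leq2\eps$. As $\eps$ is arbitrary, $\int_\cA|w|^2\to0$. Since $\mu$ is invariant, it gives no mass to the trajectories that have a transversal collision.\qed

\subsection{Proof of Corollary \ref{c:control}}
If the first estimate fails, there is a sequence as in Theorem \ref{t:support} whose measure $\mu$ vanishes above $\Omega$. Then $\mu$ is carried by the free trajectories. All of these meet $\Omega$, so $\mu=0$ by invariance, which is absurd.

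For $k=1/\h$, the estimate reads $\norm u\leq C\norm u_{L^2(\Omega)}+o(1)\norm{(\Delta+k^2)u}$. Also, no eigenfunction vanishes on $\Omega$, since $\cD$ is connected. These two properties imply observability in any positive time, by the method of \cite{BZ1}; see also \cite{Jin}.\qed

\subsection{Proof of Theorem \ref{t:gap}}
If the theorem fails, there are points $k$, which are not poles, with $\Re k=1/\h\to\infty$ and $\Im k\to0$, at which the bound is violated. They give outgoing functions $u$, of norm $1$ on a large disc, such that $P_ku=\cO(\h^{1+\eps})$ has fixed compact support. By \eqref{e:w}, $T_kw=w+\cO(\h^c)$ for some $c>0$, and $\norm w\asymp1$. As $\norm{T_k}\leq1+o(1)$, we have $T_k^nw=w+o(1)$ for $n=\lfloor\mathcal K|\log\h|\rfloor$ and any fixed $\mathcal K$. For $\mathcal K$ large this contradicts Theorem \ref{t:main}(ii).\qed

\begin{rem}
The proof is by contradiction, and gives no value for the constants. It uses dimension two in an essential way, in Lemma \ref{l:stairs} and in Section \ref{s:end}. It does not decide whether a Sinai billiard with finite horizon is quantum uniquely ergodic.
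\end{rem}

\section{A few definitions\label{s:def}}

We refer to \cite{Zw} for semiclassical analysis, and to \cite{DZ} for scattering theory.

\subsection*{Semiclassical measures}
A semiclassical measure of $(u_\h)$ is a weak limit of the distributions $b\mapsto\la\mathrm{Op}_\h(b)u_\h,u_\h\ra$. If $\norm{u_\h}=1$ and $Pu_\h=o(\h)$ on a Sinai billiard, it is a probability measure on $S^*\cD$. It is invariant under the billiard flow, in which tangent rays go straight on \cite{GL,B2}.

\subsection*{Wave packets}
For $z=(\varphi_0,p)$ and $|\varphi-\varphi_0|<\pi$, we put
$$B_z\psi(\varphi)=\h^{-1/4}\psi\big((\varphi-\varphi_0)/\sh\big)e^{ip(\varphi-\varphi_0)/\h}.$$
Fix a real $\phi\in C_c^\infty(-1,1)$ of norm $1$. Then $\phi_z=B_z\phi$, and $\cW a(z)=(2\pi\h)^{-1/2}\la a,\phi_z\ra$. The same formulas are used on the line, including with $\h=1$.

Let $U$ be a compactly microlocalized Fourier integral operator of order $0$, associated with a canonical transformation $\chi$. Then
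\begin{equation}\label{e:fio}
|\la U\phi_z,\phi_{z'}\ra|\leq C_N\big(1+\h^{-1/2}|z'-\chi(z)|\big)^{-N}.
\end{equation}
By Schur's test, $\cW U\cW^*$ is carried by the graph of $\chi$. Composing it with an operator carried by some relation gives an operator carried by the composed relation. If $z=z_\h$ converges, then up to a phase $B_{\chi(z)}^*UB_z$ converges to the metaplectic operator of $d\chi$, times the modulus of the principal symbol. The convergence is that of the matrix elements \eqref{e:fio}. Because of their uniform decay, it also applies to bounded families of tempered distributions.

\subsection*{Densities and the scattering matrix}
The free wave with density $a\in L^2(S^1)$ is
$$E_ka(x)=(2\pi\h)^{-1/2}\int e^{ikx\cdot\omega}a(\varphi)\,d\varphi.$$
The Fourier transform in polar coordinates conjugates $\sqrt{-\Delta}$ microlocally to $D_t$, where $t$ is the position along the line. Consequently, if $P_ku=\cO(\h\eps)$ near a segment, then $u=E_ka+\cO(\eps+\h)$ microlocally along it. This $a$ is the density of $u$ on the segment. If $k=1/\h$ and $\eps=\cO(\h^\infty)$, the error is $\cO(\h^\infty)$.

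Let $E_{O,k}a$ be the Dirichlet solution outside $O$ that differs from $E_ka$ by an outgoing wave. It differs from $E_kS_O(k)a$ by an incoming wave, and this defines $S_O(k)$. Thus $E_{O,k}=E_k$ microlocally at points whose backward ray misses $O$, and $E_{O,k}=E_kS_O(k)$ at points whose forward ray misses $O$.

A single obstacle is nontrapping, so its cutoff resolvent is $\cO(\h)$ for $|k-1/\h|\leq1$. For these $k$, the operator $E_{O,k}$ is bounded into $L^2_{\rm loc}$, and $S_O(k)$ is bounded and holomorphic, with $S_O(\bar k)^*=S_O(k)^{-1}$.

Let $\psi$ be a cutoff, and let $u$ vanish on $\partial O$ with $P_ku=\cO(\h\eps)$ near $\supp\psi$. Green's formula gives $E_{O,\bar k}^*[P_k,\psi]u=\cO(\h\eps)$. On a segment along which $\psi$ goes from $0$ to $1$, the operator $\frac i{2\h}E_{\bar k}^*[P_k,\psi]E_k$ is microlocally the identity. So the densities $a^-$ and $a^+$ of $u$, on the rays that enter and leave $\{\psi=1\}$, satisfy the \emph{flux formula}
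\begin{equation}\label{e:flux}
a^+=S_O(k)a^-,
\end{equation}
with the same errors as above.

\begin{thebibliography}{99}

\bibitem{Aa} S.~Aaronson, \emph{Quantum computing and hidden variables}, Phys. Rev. A 71 (2005), 032325.

\bibitem{An} N.~Anantharaman, \emph{Entropy and the localization of eigenfunctions}, Ann. of Math. 168 (2008), 435--475.

\bibitem{An10} N.~Anantharaman, \emph{Exponential decay for products of Fourier integral operators}, Methods Appl. Anal. 18 (2011).

\bibitem{AN} N.~Anantharaman, S.~Nonnenmacher, \emph{Half-delocalization of eigenfunctions for the Laplacian on an Anosov manifold}, Ann. Inst. Fourier 57 (2007), 2465--2523.

\bibitem{AS} N.~Anantharaman, L.~Silberman, \emph{A Haar component for quantum limits on locally symmetric spaces}, arXiv:1009.4927.

\bibitem{BD} J.~Bourgain, S.~Dyatlov, \emph{Spectral gaps without the pressure condition}, Ann. of Math. 187 (2018), 825--867.

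\bibitem{B1} N.~Burq, \emph{D\'ecroissance de l'\'energie locale de l'\'equation des ondes pour le probl\`eme ext\'erieur et absence de r\'esonance au voisinage du r\'eel}, Acta Math. 180 (1998), 1--29.

\bibitem{B2} N.~Burq, \emph{Semi-classical estimates for the resolvent in nontrapping geometries}, Int. Math. Res. Not. (2002), 221--241.

\bibitem{BZ1} N.~Burq, M.~Zworski, \emph{Geometric control in the presence of a black box}, J. Amer. Math. Soc. 17 (2004), 443--471.

\bibitem{BZ2} N.~Burq, M.~Zworski, \emph{Eigenfunctions for partially rectangular billiards}, arXiv:math/0312098.

\bibitem{CM} N.~Chernov, R.~Markarian, \emph{Chaotic billiards}, Math. Surveys Monogr. 127, Amer. Math. Soc., 2006.

\bibitem{DJ} S.~Dyatlov, L.~Jin, \emph{Semiclassical measures on hyperbolic surfaces have full support}, Acta Math. 220 (2018), 297--339.

\bibitem{DJN} S.~Dyatlov, L.~Jin, S.~Nonnenmacher, \emph{Control of eigenfunctions on surfaces of variable curvature}, J. Amer. Math. Soc. 35 (2022), 361--465.

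\bibitem{DZ} S.~Dyatlov, M.~Zworski, \emph{Mathematical theory of scattering resonances}, Grad. Stud. Math. 200, Amer. Math. Soc., 2019.

\bibitem{GL} P.~G\'erard, \'E.~Leichtnam, \emph{Ergodic properties of eigenfunctions for the Dirichlet problem}, Duke Math. J. 71 (1993), 559--607.

\bibitem{Ho} M.~Hochman, \emph{Dynamics on fractals and fractal distributions}, arXiv:1008.3731.

\bibitem{Ik} M.~Ikawa, \emph{Decay of solutions of the wave equation in the exterior of several convex bodies}, Ann. Inst. Fourier 38 (1988), 113--146.

\bibitem{Iv} O.~Ivanovici, \emph{On the Schr\"odinger equation outside strictly convex obstacles}, Anal. PDE 3 (2010), 261--293.

\bibitem{Jin} L.~Jin, \emph{Control for Schr\"odinger equation on hyperbolic surfaces}, Math. Res. Lett. 25 (2018), 1865--1877.

\bibitem{Ko} P.~Koosis, \emph{The logarithmic integral I}, Cambridge University Press, 1988.

\bibitem{MT1} R.~Melrose, M.~Taylor, \emph{Near peak scattering and the corrected Kirchhoff approximation for a convex obstacle}, Adv. Math. 55 (1985), 242--315.

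\bibitem{MT2} R.~Melrose, M.~Taylor, \emph{Boundary problems for wave equations with grazing and gliding rays}, monograph.

\bibitem{NZ} S.~Nonnenmacher, M.~Zworski, \emph{Quantum decay rates in chaotic scattering}, Acta Math. 203 (2009), 149--233.

\bibitem{SZ} J.~Sj\"ostrand, M.~Zworski, \emph{Fractal upper bounds on the density of semiclassical resonances}, Duke Math. J. 137 (2007), 381--459.

\bibitem{SBT} D.~Sutter, M.~Berta, M.~Tomamichel, \emph{Multivariate trace inequalities}, Comm. Math. Phys. 352 (2017), 37--58.

\bibitem{V1} L.~Vacossin, \emph{Spectral gap for obstacle scattering in dimension 2}, arXiv:2201.08259.

\bibitem{V2} L.~Vacossin, \emph{Resolvent estimates in strips for obstacle scattering in 2D and local energy decay for the wave equation}, arXiv:2211.17003.

\bibitem{ZZ} S.~Zelditch, M.~Zworski, \emph{Ergodicity of eigenfunctions for ergodic billiards}, Comm. Math. Phys. 175 (1996), 673--682.

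\bibitem{Z90} M.~Zworski, \emph{High frequency scattering by a convex obstacle}, Duke Math. J. 61 (1990), 545--634.

\bibitem{Zw} M.~Zworski, \emph{Semiclassical analysis}, Grad. Stud. Math. 138, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
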